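\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\VE}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bn}[1]{[\![#1]\!]}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Optimal Multiple Polynomial Recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_\ell\in\Z[n]$ be linearly independent polynomials with a common root to every modulus, let $v_1,\dots,v_\ell\in\Z^D$ and let $0<\VE\le1/2$. We show that if $N\geq\exp\exp(\VE^{-C})$ and $A\subseteq\{1,\dots,N\}^D$, then
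\[\frac{|A\cap(A-P_1(n)v_1)\cap\dots\cap(A-P_\ell(n)v_\ell)|}{N^D}>\left(\frac{|A|}{N^D}\right)^{\ell+1}-\VE\]
for some $n$ at which the $P_i$ take distinct non-zero values.

We also show that, for arbitrary commuting measure preserving transformations, the corresponding $\VE$-optimal return times have density at least $\exp(-\VE^{-C})$ in every sufficiently long interval. In general this density is best possible, apart from the value of $C$. These results make the multiple recurrence theorems of Frantzikinakis--Kra and Frantzikinakis--Kuca effective, with no assumption on the degrees of the polynomials.
\end{abstract}
\maketitle

\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Background}
Khintchine's recurrence theorem says that a set $A$ in a probability preserving system returns to itself, with bounded gaps between returns, in measure almost $\mu(A)^2$. Furstenberg showed that the return times may be taken among the values of any integer polynomial vanishing at $0$. For multiple recurrence the analogous statement fails for long arithmetic progressions \cite{BHK}, but it holds for independent polynomials.

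We call $P_1,\dots,P_\ell\in\Z[n]$ an \emph{independent intersective family} if they are linearly independent and have a common root modulo every natural number. For instance, they may be linearly independent and vanish at $0$. A \emph{system} is a probability space $(X,\mu)$ with commuting invertible measure preserving transformations $T_1,\dots,T_\ell$. For measurable $A\subseteq X$ we write
\[I_A(n)=\mu\bigl(A\cap T_1^{-P_1(n)}A\cap\dots\cap T_\ell^{-P_\ell(n)}A\bigr).\]

\begin{thmA}[Frantzikinakis and Kra \cite{FKra}, Frantzikinakis and Kuca \cite{FKuca}]
For every independent intersective family, every system, every $A$ and every $\VE>0$, the set
\be
R(A,\VE)=\{n\in\N\,:\,I_A(n)>\mu(A)^{\ell+1}-\VE\}
\ee
has bounded gaps.
\end{thmA}

The paper \cite{FKra} treats a single transformation and \cite{FKuca} treats commuting ones; see \cite{BZ} for the formulation with intersective families. Mixing systems show that $\mu(A)^{\ell+1}$ cannot be increased. The proofs give no bound for the density of $R(A,\VE)$, nor for the point at which the finite version of the theorem begins to hold. For one polynomial both were supplied by Lyall and Magyar.

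\begin{thmB}[Lyall and Magyar \cite{LM}]
Let $P\in\Z[n]$ vanish at $0$ and put $K=\exp\exp(C\VE^{-1}\log\VE^{-1})$. If $N\geq K$ and $A\subseteq\{1,\dots,N\}$ has density $\delta$, then $|A\cap(A+P(n))|>(\delta^2-\VE)N$ for some $n\in\N$. For $A\subseteq\N$, the $\VE$-optimal return times have density at least $1/K$ in all long intervals.
\end{thmB}

\begin{Rem}
For $\ell\geq2$, effective results in the integers are known when the degrees are distinct. Peluse, Prendiville and Shao \cite{PPS} treated the pattern $(x,y),(x+n,y),(x,y+n^2)$. Shao and Wang \cite{SW} treated polynomials of distinct degrees in one dimension, building on Peluse \cite{Pel2}. Guo, Miao and Zhan \cite{GMZ} treated monomials of distinct degrees in higher dimensions, using the inverse theorem of \cite{KMPWW}. General independent families are understood over prime fields \cite{Pel1,Kuca}. In the integers we know of no published bound for optimal recurrence along a general independent family, even for a single transformation.
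\end{Rem}

\subsection{Statement of Main Results}
We prove analogues of both parts of Theorem B in the full generality of Theorem A. Throughout, $P_1,\dots,P_\ell$ is an independent intersective family of degree at most $k$, $0<\VE\leq1/2$ and $[N]=\{1,\dots,N\}$. The constants $C$ depend only on the polynomials and, in Theorem \ref{finite}, on the vectors $v_i$.

\begin{thm}\label{finite}
Let $v_1,\dots,v_\ell\in\Z^D$ and $A\subseteq[N]^D$. The number of $n\in[L]$ for which
\be\label{popular}
\frac{|A\cap(A-P_1(n)v_1)\cap\dots\cap(A-P_\ell(n)v_\ell)|}{N^D}>\left(\frac{|A|}{N^D}\right)^{\ell+1}-\VE
\ee
is at least $\exp(-\VE^{-C})L$, for all integers $\exp(\VE^{-C})\leq L\leq N^{1/(k+1)}$ outside a union of at most $\VE^{-C}$ intervals of the form $[Y,Y^C]$.

In particular, if $N\geq\exp\exp(\VE^{-2C})$, then \eqref{popular} holds for some $n\in\N$ with $P_1(n),\dots,P_\ell(n)$ distinct and non-zero.
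\end{thm}

\begin{thm}\label{infinite}
For every system and every measurable set $A$ there exists $L$ such that
\[|R(A,\VE)\cap I|\geq\exp(-\VE^{-C})\,|I|\]
for all intervals $I\subseteq\N$ with $|I|\geq L$.
\end{thm}

By Furstenberg's correspondence principle, Theorem \ref{infinite} also holds for subsets of $\Z^D$, with upper Banach density in place of $\mu$. The length $L$ must depend on $A$, already when $\ell=1$ \cite{LM}.

\begin{Rem}
The density in Theorem \ref{infinite} cannot in general exceed $\exp(-c/\VE)$, see Section \ref{examples}. We do not claim that the bound on $N$ in Theorem \ref{finite} has the right shape. A single exponential may be true there as well, but our method does not give it.
\end{Rem}

Both theorems follow from one finitary statement about systems. We say that a finite set $\cM$ of integers $M_1<M_2<\cdots$ is \emph{$C$-lacunary above $Z$} if $M_1\geq Z^C$ and $M_{j+1}\geq M_j^C$ for all $j$.

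\begin{thm}\label{main}
Let $\cM$ be $C$-lacunary above $\exp(\VE^{-C})$, with $|\cM|\geq\VE^{-C}$. For every system and every measurable set $A$ there exist $M\in\cM$, $1\le q\leq\exp(\VE^{-C})$ and $r\in\Z$ such that
\[\mathop{\E}_{\substack{n\in[M]\\ n\equiv r\ (q)}}I_A(n)\geq\mu(A)^{\ell+1}-\VE.\]
\end{thm}

\subsection{An outline of the paper}
Repeated degrees cause a difficulty that is absent both from prime fields and from the ergodic limit. For $n\leq M$ the pattern $x,\ x+n^2,\ x+2n^2+n$ looks like an arithmetic progression at all scales between $M$ and $M^2$. The independence of the polynomials therefore yields structure only at scale $M$, whereas the usual inductions need structure at scale $M^2$.

We deal with this by carrying many values of $M$ through the induction together. At each step we find two groups of scales whose dual functions have a piece of structure in common. The larger scales are used to simplify that structure. What results is short compared with the larger scales, but long compared with the smaller ones, and we continue with the latter.

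Section \ref{pre} collects standard tools. In Section \ref{red} we reduce Theorem \ref{main} to two propositions. The first is an inverse theorem, proved in Sections \ref{pet} and \ref{inv}. The second is a martingale inequality. It shows that only $O(\log\VE^{-1})$ moduli need be tried, where an energy increment would need $\VE^{-O(1)}$, and this saves one exponential in the density. Theorems \ref{finite} and \ref{infinite} are deduced in Section \ref{deduce}, and Section \ref{examples} contains two examples.

Several ingredients come from earlier work. The differencing scheme is Bergelson's PET induction \cite{Ber}. Degree lowering, with its interchange of differences and dual functions, is due to Peluse and Prendiville \cite{Pel1,PP}. Moving a polynomial from one transformation to another, and the notion of type, come from \cite{FKuca}. Our induction on depth does the work of the concatenation theorems of \cite{TZ,KKL}. Pigeonholing over widely separated scales is used in \cite{LM}, following Bourgain, and using structure found at one scale on a much smaller one is basic to \cite{Walsh}.

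\section{Preliminaries}\label{pre}

\subsection{Box norms}
Let $(T^v)_{v\in\Z^D}$ be a measure preserving action on $(X,\mu)$, and write $T^vf=f\circ T^v$. A function is called \emph{bounded} if it is measurable and of modulus at most $1$. We write $e(t)=e^{2\pi it}$, and $\|t\|_\T$ for the distance from $t$ to $\Z$.

For a finite multiset $B\subseteq\Z^D$ put $\cA_Bf=\E_{a\in B}T^af$. Sums and differences of multisets are taken with multiplicity, and $v[H]=\{v,2v,\dots,Hv\}$. Let $\Delta_hf=T^hf\cdot\overline f$, and for a tuple $h$ let $\Delta_h$ be the composition of the $\Delta_{h_i}$. For $s\geq1$ define
\be
\bn{f}_{B_1,\dots,B_s}=\mathop{\E}_{\substack{h_i\in B_i-B_i\\ i\leq s}}\int\Delta_hf\,d\mu
=\mathop{\E}_{\substack{h_i\in B_i-B_i\\ i<s}}\|\cA_{B_s}\Delta_hf\|_2^2.
\ee
This is non-negative, symmetric in the $B_i$, and unchanged when $f$ is translated. Averaging operators are contractions on $L^2$, so
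\be\label{mono}
\bn{f}_{\dots,B+B'}\leq\bn{f}_{\dots,B}.
\ee
For bounded $f$ and $a\in\N$, replacing $v[H]$ by $v[H]+av[H']$ causes an error $O(aH'/H)$. Hence
\be\label{shrink}
\bn{f}_{\dots,v[H]}\leq\bn{f}_{\dots,av[H']}+O(aH'/H).
\ee

\subsection{The Cauchy--Schwarz inequality}
Let $y,h_1,\dots,h_s$ be independent random variables, where $s\geq0$. In our applications $y$ consists of the point $x\in X$ and all other variables being averaged. A \emph{lower order factor} is a product $g=g_1\cdots g_s$ of bounded functions of $(y,h)$ in which $g_i$ does not depend on $h_i$. Thus $g=1$ if $s=0$.

Let $h'$ be an independent copy of $h$. For $\omega\in\{0,1\}^s$ let $h^\omega_i$ be $h_i$ if $\omega_i=0$ and $h_i'$ otherwise. With $\mathcal C$ denoting conjugation, put $\Box K=\prod_\omega\mathcal C^{|\omega|}K(y,h^\omega)$. Then $s$ applications of the Cauchy--Schwarz inequality give the standard estimate
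\be\label{CS}
|\E_{y,h}\,Kg|^{2^s}\leq|\E_{y,h,h'}\,\Box K|.
\ee
In particular, for bounded $f$ and $s\geq1$,
\be\label{CS1}
\Bigl|\E_{h_i\in B_i}\int T^{h_1+\dots+h_s}f\cdot g\,d\mu\Bigr|^{2^s}\leq\bn{f}_{B_1,\dots,B_s}.
\ee
Note that $\Delta_hf$ is $T^{h_1+\dots+h_s}f$ times a lower order factor. So \eqref{CS} and \eqref{mono} also give, for $s\geq0$,
\be\label{CS2}
\Bigl|\E_{t\in B-B}\,\E_{h_i\in B_i-B_i}\int\Delta_h\Delta_tf\cdot g\,d\mu\Bigr|^{2^s}\leq\bn{f}_{B_1,\dots,B_s,B}.
\ee
In \eqref{CS1} and \eqref{CS2} we may average over further variables, and translate $f$ by an amount that depends on them but not on $h$.

\begin{lem}\label{two}
Let $G=\sum_b\lambda_bG_b$ be a convex combination of bounded functions. Suppose that $\bn{G}_{B_1,\dots,B_s}\geq\alpha$ and that every $\lambda_b\leq\alpha/2$. Then there are $b\neq b'$ with
\[\Bigl|\mathop{\E}_{\substack{h_i\in B_i-B_i\\ i<s}}\int\cA_{B_s}\Delta_hG_b\cdot\overline{\cA_{B_s}\Delta_hG_{b'}}\,d\mu\Bigr|\geq(\alpha/2)^{2^{s-1}}.\]
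\end{lem}

\begin{proof}
Write $\bn{G}=\E_{a_i,a_i'\in B_i}\int\prod_\omega\mathcal C^{|\omega|}T^{a^\omega_1+\dots+a^\omega_s}G\,d\mu$ and expand every copy of $G$. The terms in which the vertices $(0,\dots,0,0)$ and $(0,\dots,0,1)$ receive the same index have total weight at most $\alpha/2$. So some term in which they receive indices $b\neq b'$ has modulus at least $\alpha/2$. Its integrand is
$T^{a_1+\dots+a_{s-1}}(T^{a_s}G_b\cdot\overline{T^{a_s'}G_{b'}})$
times a lower order factor in $a_1,\dots,a_{s-1}$. Now apply \eqref{CS}.
\end{proof}

\subsection{Weyl's inequality}
We use the following standard form, see \cite[Proposition 4.3]{GT}.

\begin{lem}\label{weyl}
If $0<\eta\leq1/2$ and $|\E_{n\in[M]}e(\beta_0+\beta_1n+\dots+\beta_kn^k)|\geq\eta$, then there is $1\leq q'\leq\eta^{-O_k(1)}$ with $\|q'\beta_j\|_\T\leq\eta^{-O_k(1)}M^{-j}$ for $1\leq j\leq k$.
\end{lem}

\section{Reduction to two key propositions}\label{red}

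Let $p_1,\dots,p_\ell\in\Q[n]$ be monic of degree at most $k$, with $1,p_1,\dots,p_\ell$ linearly independent. Fix $d_0\in\N$ with all $d_0p_i\in\Z[n]$. Let $0\leq m\leq\ell$ and let $v_1,\dots,v_m\in\Z^D$ be non-zero. Given a multiple $q\in\N$ of $d_0$, an integer $r$, bounded functions $f_0,\dots,f_m$ and measurable $\theta_{m+1},\dots,\theta_\ell:X\to\R$, we define
\be\label{Lambda}
\Lambda_M=\mathop{\E}_{\substack{n\in[M]\\ n\equiv r\ (q)}}\int e\Bigl(\sum_{i>m}\theta_i\,p_i(n)\Bigr)\,f_0\prod_{i=1}^mT^{\fl{p_i(n)}v_i}f_i\,d\mu.
\ee
The integer parts are harmless, since $p_i(n)-\fl{p_i(n)}$ is constant on the progression. The phases are included only for the sake of the induction.

\begin{propn}\label{inverse}
There is $C\in\N$, depending only on $d_0$, the $p_i$ and the $v_i$, with the following property. Let $0<\eta\leq1/2$, let $H\in\N$, and let $Q\in\N$ be a multiple of $(\lceil\eta^{-C}\rceil!\,q)^C$. Let $\cM$ be $C$-lacunary above $QH$, with $|\cM|\geq\eta^{-C}$. If $\E_{M\in\cM}|\Lambda_M|\geq\eta$, then
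\begin{itemize}
\item[(a)] $\bn{f_i}_{Qv_i[H]}\geq\eta^C$ for $1\leq i\leq m$;
\item[(b)] $\mu\{x\,:\,f_0(x)\neq0\text{ and }\|Q\theta_i(x)\|_\T\leq1/H\text{ for all }i>m\}\geq\eta^C$.
\end{itemize}
\end{propn}

The structure in (a) has a larger modulus than the progression we started from. The second proposition shows that this mismatch can be tolerated. It is a robust form of Chu's inequality \cite{Chu}, which covers the case $t_1=\dots=t_\ell=0$.

\begin{propn}\label{mart}
Let $(X,\mu,S_1,\dots,S_\ell)$ be a system and let $\mu(A)=\delta>0$. Let $q_1\,|\,q_2\,|\cdots|\,q_{J+1}$ be natural numbers, and let $g_{i,j}$ be the conditional expectation of $1_A$ on the $S_i^{q_j}$-invariant sets. If $J\geq C_\ell\log(1/\VE\delta)$, then there is $1\leq j\leq J$ such that
\be\label{martineq}
\int1_A\prod_{i=1}^\ell S_i^{t_i}g_{i,j+1}\,d\mu\geq(1-\VE)\delta^{\ell+1}\qquad\text{for all }t_1,\dots,t_\ell\in q_j\Z.
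\ee
\end{propn}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\delta=\mu(A)\geq\VE$. If an integer combination of the $P_i$ is constant, then that constant is divisible by every modulus. Hence $1,P_1,\dots,P_\ell$ are linearly independent. Let $\lambda_i$ be the leading coefficient of $P_i$, and put $p_i=P_i/\lambda_i$, $S_i=T_i^{\lambda_i}$ and $d_0=|\lambda_1\cdots\lambda_\ell|$. We work with the $\Z^\ell$-action $S$ generated by the $S_i$.

Let $C_0$ be the constant of Proposition \ref{inverse} for $m=\ell$ and $v_i=e_i$, the standard basis. Put $\eta=\VE/4\ell$, and let $J=O(\log\VE^{-1})$ be large enough for Proposition \ref{mart} with $\VE/4$ in place of $\VE$. Define
\[q_1=1,\qquad q_{j+1}=(\lceil\eta^{-C_0}\rceil!\,d_0q_j)^{C_0}.\]
Since $J$ is logarithmic, $q_{J+1}\leq\exp(\VE^{-O(1)})$. Let $r_j$ be a common root of the $P_i$ modulo $d_0q_j$. If $n\equiv r_j\pmod{d_0q_j}$, then $p_i(n)\in q_j\Z$ and $T_i^{P_i(n)}=S_i^{p_i(n)}$.

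We next choose the scales. Mark every $(\lceil\eta^{-C_0}\rceil+1)$-th element of $\cM$. The $\ell J$ quantities $\bn{1_A}_{q_{j+1}e_i[H]}$ lie in $[0,1]$. By \eqref{shrink}, each increases by at most $O(1/\min\cM)$ as $H$ passes from one marked element to the next. If $C$ is large, the pigeonhole principle gives consecutive marked elements $H<H'$ with
\be\label{stable}
\bn{1_A}_{q_{j+1}e_i[H]}-\bn{1_A}_{q_{j+1}e_i[H']}\leq\eta^{C_0}/2\qquad(i\leq\ell,\ j\leq J).
\ee
Let $\cM'=\cM\cap(H,H')$ and $R=q_{J+1}(\max\cM')^{k+1}$.

In order to use exact conditional expectations we cut the orbits into boxes. Let $\widetilde X=X\times\{0,\dots,R-1\}^\ell$, and let $\widetilde S_i$ add $1$ modulo $R$ to the coordinate $y_i$. The set $\widetilde A=\{(x,y):S^yx\in A\}$ has measure $\delta$. A shift by $t\in\Z^\ell$ wraps around on a set of measure $O(|t|/R)$. So the averages at scales $M\in\cM'$, and the quantities $\bn{\,\cdot\,}_{q_{j+1}e_i[H]}$, are the same for $\widetilde A$ as for $A$ up to $O(1/\min\cM)$.

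Let $g_{i,j}$ be the conditional expectations of $1_{\widetilde A}$ from Proposition \ref{mart}. By \eqref{shrink},
\[\|g_{i,j+1}\|_2^2=\bn{1_A}_{q_{j+1}e_i[R/q_{j+1}]}\geq\bn{1_A}_{q_{j+1}e_i[H']}-O(R/H').\]
Orthogonality and \eqref{stable} therefore give
\[\bn{1_{\widetilde A}-g_{i,j+1}}_{q_{j+1}e_i[H]}=\bn{1_{\widetilde A}}_{q_{j+1}e_i[H]}-\|g_{i,j+1}\|_2^2<\eta^{C_0}.\]

Now take $j$ from Proposition \ref{mart}, and put $q=d_0q_j$ and $r=r_j$. Consider $\E_{M\in\cM'}\Lambda_M$ on $\widetilde X$, with all functions equal to $1_{\widetilde A}$. By Proposition \ref{inverse}(a) with $Q=q_{j+1}$, we may replace $f_i$ by $g_{i,j+1}$ for $i=1,\dots,\ell$ in turn, at a cost of at most $\eta$ each time. By \eqref{martineq} the resulting average is at least $\delta^{\ell+1}-\VE/4$. So the original average for $A$ is at least $\delta^{\ell+1}-\VE/2-O(1/\min\cM)$, and some $M\in\cM'$ has the required property.
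\qed

\subsection{Proof of Proposition \ref{mart}}
The idea is that an increment of the martingales $g_{i,j}$ causes a loss only at its own level, but a comparable gain at all later levels. So \eqref{martineq} can keep failing only if the increments grow geometrically.

Suppose that \eqref{martineq} fails for every $1\leq j\leq J$, with shifts $t_{i,j}\in q_j\Z$. Let $\cF_{i,j}$ be the $\sigma$-algebra of $S_i^{q_j}$-invariant sets, let $\cF_{i,0}$ be trivial, and put $g_{i,0}=\delta$. We write $\E$ for expectation with respect to $\mu$, and $\E_A$ for expectation with respect to $\mu(\,\cdot\mid A)$. Implied constants depend only on $\ell$.

For $0\leq j\leq J$ let $\rho_{i,j}=g_{i,j+1}/g_{i,j}$, taken to be $1$ where $g_{i,j}=0$. Define
\[d_{i,j}=\E\bigl((\sqrt{\rho_{i,j}}-1)^2\mid\cF_{i,j}\bigr),\qquad
\xi_{i,j}=\min(S_i^{t_{i,j}}\rho_{i,j},2)-1,\qquad a_{i,j}=d_{i,j}+\xi_{i,j}^2,\]
with the convention that $\xi_{i,0}=0$. Note that $|\xi_{i,j}|\le1$ and $a_{i,j}\leq3$.

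Fix $i,j$ and drop the subscripts. We have $\E(\rho\mid\cF)=1$, and $\E_A(W\mid\cF)=\E(\rho W\mid\cF)$ whenever $W$ is $\cF_{i,j+1}$-measurable. Since $S^t$ fixes the sets in $\cF$, the functions $S^t\rho$ and $\rho$ have the same conditional law under $\mu$. Hence $\E(\xi^2\mid\cF)\leq9d$ and $\E(\xi\mid\cF)=-\E((\rho-2)_+\mid\cF)$. We also have
\[\rho\leq2+2(\sqrt\rho-1)^2\qquad\text{and}\qquad|\rho-1|\leq2|\sqrt\rho-1|+(\sqrt\rho-1)^2.\]
Together with the Cauchy--Schwarz inequality, these give
\be\label{xi}
\E_A(\xi^2\mid\cF)\leq20d\qquad\text{and}\qquad\E_A(\xi\mid\cF)\geq-9d.
\ee
Since $\sqrt\rho\leq(1+\rho)/2$, it follows that $\E(\sqrt\rho\,a\mid\cF)\leq16d$. As $\E(\sqrt\rho\mid\cF)=1-d/2$, we obtain
\[\E_A(\rho^{-1/2}e^{a/64}\mid\cF)\leq\E(\sqrt\rho\,(1+a/32)\mid\cF)\leq1.\]
Multiplying these inequalities over the levels shows that
\be\label{Z}
Z_{i,j}=(\delta/g_{i,j})^{1/4}\exp\Bigl(\frac1{128}\sum_{j'<j}a_{i,j'}\Bigr)\qquad\text{satisfies}\qquad\E_AZ_{i,j}^2\leq1.
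\ee

Put $a_j=\sum_ia_{i,j}$, $V_j=\sum_{j'<j}a_{j'}$ and $Y_j=\prod_i(g_{i,j}/\delta)$. Then $Y_j\prod_iZ_{i,j}^4=e^{V_j/32}$ almost everywhere on $A$. With $\kappa=1/(32(4\ell+1))$, the arithmetic-geometric mean inequality gives
\be\label{AMGM}
Y_j\geq1+(4\ell+1)(e^{\kappa V_j}-1)+4\sum_i(1-Z_{i,j}).
\ee
Let $\Psi_j=\E_Ae^{\kappa V_j}\geq1$. Taking expectations in \eqref{AMGM} shows that $\Psi_j\leq\E_AY_j\leq\delta^{-\ell}$.

Now let $j\geq1$ and $\Xi=\prod_i(1+\xi_{i,j})\geq0$. Since $g_{i,j}$ is invariant under $S_i^{t_{i,j}}$, the failure of \eqref{martineq} implies that
\be\label{fail}
\E_AY_j\Xi<1-\VE.
\ee
We multiply \eqref{AMGM} by $\Xi$ and estimate the three resulting terms, using $(\Xi-1)^2=O(a_j)$. First, $\E_A\Xi\geq1-O(\E_Aa_j)$ by \eqref{xi}. Second, $\Xi\geq\frac12-\frac12(\Xi-1)^2$, so
\[\E_A(e^{\kappa V_j}-1)\Xi\geq\tfrac12(\Psi_j-1)-O(\E_Ae^{\kappa V_j}a_j).\]
Third, \eqref{Z} gives $\E_A(1-Z_{i,j})^2\leq2\E_A(1-Z_{i,j})$, so
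\[\E_A(1-Z_{i,j})\Xi\geq\E_A(1-Z_{i,j})-\tfrac12\E_A(1-Z_{i,j})^2-\tfrac12\E_A(\Xi-1)^2\geq-O(\E_Aa_j).\]
Finally, $\Psi_{j+1}-\Psi_j\geq\kappa\,\E_Ae^{\kappa V_j}a_j$. Comparing with \eqref{fail}, we find that
\[\Psi_{j+1}-\Psi_j\geq c\,(\Psi_j-1+\VE)\]
for some $c=c(\ell)>0$. Therefore $(1+c)^J\VE\leq\Psi_{J+1}\leq\delta^{-\ell}$, which is false if $C_\ell$ is large.
\qed

\section{Control by box norms}\label{pet}

We need a version of PET induction whose directions avoid a prescribed subspace.

\begin{lem}\label{PET}
Let $R_0=0$, and let $R_1,\dots,R_m\in\Z^D[n]$ be non-constant of degree at most $k$, with $R_m$ of the largest degree. If $R_m$ is linear, assume that $m=1$. Suppose that for $0\leq i<m$ the difference $R_m-R_i$ is non-constant, with leading coefficient $a_i$. Put
\[c(z)=z_0a_0+\dots+z_{m-1}a_{m-1}\qquad(z\in\Z^m).\]
Let $U$ be a subspace of $\Q^m$ containing none of the standard basis vectors. Let $f_0,\dots,f_m$ be bounded, let $\pi_x\in\R[n]$ have degree at most $k$ and depend measurably on $x$, and suppose that
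\[\Bigl|\E_{n\in[M]}\int e(\pi_x(n))\,f_0\prod_{i=1}^mT^{R_i(n)}f_i\,d\mu\Bigr|\geq\eta,\]
where $0<\eta\le1/2$ and $M\geq\eta^{-C}H$ with $C=C(k,m)$. Then there are $1\le s\leq C$ and $z^1,\dots,z^s\in\Z^m\setminus U$, with entries of modulus at most $\eta^{-C}$, such that
\[\bn{f_m}_{c(z^1)[H],\dots,c(z^s)[H]}\geq\eta^C.\]
\end{lem}

\begin{proof}
If $R_m$ is linear, replace $n$ by $n+t_1+\dots+t_{k+1}$ and average over $t_i\in[H]$. The phase becomes a lower order factor, and \eqref{CS1} gives the result with every $c(z^i)=a_0$.

Otherwise we transform the average repeatedly. At each stage we have a finite set of polynomials, distinct modulo constants, each carrying a bounded function. One of them, $P$, carries $f_m$. For every other member $P'$, the leading coefficient of $P-P'$ is $c(z_{P'})$ for some \emph{label} $z_{P'}\in\Z^m\setminus U$. Initially $P=R_m$ and the labels are basis vectors. Members that differ by a constant are always merged, by multiplying suitable translates of their functions.

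Let $R$ be a member with $d=\deg(P-R)\geq2$. To \emph{difference at $R$}, translate the integrand by $-R(n)$ and apply the Cauchy--Schwarz and van der Corput inequalities, with shifts $h\in[H_0]-[H_0]$. Up to an error $O(H_0/M)$, the square of the old average is at most the mean modulus of new averages, whose polynomials are
\[(P'-R)(n+h)\quad\text{and}\quad(P'-R)(n)\qquad(P'\neq R).\]
The new distinguished member is $(P-R)(n+h)$. Its differences with the others are
\[(P-P')(n+h)\quad\text{and}\quad(P-P')(n)+\bigl[(P-R)(n+h)-(P-R)(n)\bigr],\]
where $P'=P$ is allowed in the second expression. For all but $O(1)$ values of $h$ these are non-constant, with leading coefficients of the form $c(z_{P'})$, $c(dhz_R)$ or $c(z_{P'}+dhz_R)$. Since $z_R\notin U$, each of the last two labels lies in $U$ for at most one $h$. If the old average has modulus at least $\eta^{O(1)}$, we may therefore take $H_0=\eta^{-O(1)}$ and fix an $h$ for which the new average has modulus at least $\eta^{O(1)}$ and all labels lie outside $U$.

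We first difference $k$ times at $0$, keeping $0$ as a member, with the function $1$. Each step lowers the degree of the phase, which is finally absorbed into the function carried by $0$.

From then on we choose $R$ so that $\deg(P-R)$ is maximal and, subject to this, $\deg R$ is minimal. Let $w_j$ be the number of distinct leading coefficients among the polynomials $P'-R$ of degree $j$. Differencing at $R$ produces a set with the same leading terms as these polynomials. If all its members have the same leading term, then subtracting the next $R$ lowers the maximal degree. If not, the next $R$ has the least degree $j$ in the set, and subtracting it lowers $w_j$ without changing $w_{j'}$ for $j'>j$. So $(w_k,\dots,w_1)$ decreases lexicographically, while the number of members at most doubles. After $O_{k,m}(1)$ steps all differences are linear.

We have now reached an inequality
\[\Bigl|\E_{n\in[M]}\int f_m\prod_{i=1}^sT^{-nc_i}g_i\,d\mu\Bigr|\geq\eta^{O(1)},\]
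where the $g_i$ are bounded and $c_i=c(z^i)$ for labels $z^i$ of size $\eta^{-O(1)}$. Replace $n$ by $n+t_1+\dots+t_s$ with $t_i\in[H]$, and translate by $\sum t_ic_i$. The $i$-th factor is then independent of $t_i$, and \eqref{CS1} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{inverse}}\label{inv}

\subsection{The induction}
Suppose first that $m=0$. Take $-q<r\leq0$, and choose $M\in\cM$ with $|\Lambda_M|\geq\eta$. On a set of measure at least $\eta/2$, the function $f_0$ is non-zero and the exponential sum in \eqref{Lambda} has modulus at least $\eta/2$. There we apply Lemma \ref{weyl} to $\sum_i\theta_ip_i(r+qn)=\sum_j\beta_jn^j$. The non-constant coefficients of $q^k\sum_i\theta_ip_i$ are integer combinations of $\beta_1,\dots,\beta_k$, with coefficients $O(q^k)$. By linear independence the same is true of each $d_1q^k\theta_i$, for a fixed $d_1\in\N$. Hence
\[\|Q\theta_i\|_\T\leq Q\eta^{-O(1)}q^{k+1}/M\leq1/H,\]
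which proves (b).

Now let $m\geq1$, and let $d$ be the largest degree among $p_1,\dots,p_m$. The \emph{type} is the number of pairs $i<i'\leq m$ with $\deg p_i=\deg p_{i'}=d$ and $v_i\neq v_{i'}$. Reorder so that $\deg p_m=d$ and $v_m$ is a least frequent vector among those attached to polynomials of degree $d$. Replacing $v_m$ by a different one of these vectors then lowers the type. We argue by induction on $m$ and, for fixed $m$, on the type.

In the rest of this section implied constants do not depend on $C$, which is chosen last. We use the following terminology.
\begin{itemize}
\item $Y\gtrsim1$ means that $Y\geq\eta^{O(1)}$.
\item A set $\cM'\subseteq\cM$ is \emph{large} if $|\cM'|/|\cM|\gtrsim1$.
\item A positive multiple of $q$ is \emph{admissible} if it divides $(\lceil\eta^{-O(1)}\rceil!\,q)^{O(1)}$.
\item An error is \emph{negligible} if it is $O((\min\cM)^{-1/2})$.
\end{itemize}
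The argument has $O(1)$ steps. So for large $C$ every admissible number that occurs divides $Q$, and negligible errors do not affect inequalities $Y\gtrsim1$. Moreover, any inductive hypothesis may be applied with $\eta^{O(1)}$ in place of $\eta$, an admissible number in place of $q$, and a large set in place of $\cM$. In its conclusion we may use either the given $Q$ or an admissible modulus.

\begin{lem}\label{move}
Let $b=v_m$, or let $b=v_m-v_i\neq0$ with $\deg p_i=d$. Suppose that there is an admissible $q'$ such that $\|T^{tb}f_m-f_m\|_\infty$ is negligible whenever $q'\,|\,t$ and $|t|\leq(\max\cM)^{k+1}$. Then the conclusions of Proposition \ref{inverse} hold.
\end{lem}

\begin{proof}
Split the progression into classes modulo $qq'$, and choose a class $r'\in[qq']$ on which $\E_M|\Lambda_M|\geq\eta/2$. On this class $q'$ divides $p_m(n)-p_m(r')$. So, with negligible error,
\[T^{\fl{p_m(n)}v_m}f_m=T^{\fl{p_m(n)}(v_m-b)}\bigl(T^{\fl{p_m(r')}b}f_m\bigr).\]

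If $b=v_m$, we absorb this factor into $f_0$ and put $\theta_m=0$. Induction on $m$ gives (b), and (a) for $i<m$. For $i=m$, note that $\bn{f_m}_{Qv_m[H]}$ differs negligibly from $\|f_m\|_2^2\geq\eta^2$.

If $b=v_m-v_i$, the new average has lower type. Induction gives (b), gives (a) for the indices below $m$, and shows that $\bn{f_m}_{Qv_i[H]}\gtrsim1$. The last quantity differs negligibly from $\bn{f_m}_{Qv_m[H]}$.
\end{proof}

We now introduce a third parameter of induction. Put $R_i(n)=\fl{p_i(r+qn)}v_i$. These polynomials satisfy the assumptions of Lemma \ref{PET}, because $1,p_1,\dots,p_m$ are linearly independent. Let $a_i$ and $c(z)$ be as in that lemma. There are three possibilities for $a_i$.
\begin{itemize}
\item If $i=0$ or $\deg p_i<d$, then $a_i=q^dv_m$.
\item If $\deg p_i=d$ and $v_i\neq v_m$, then $a_i=q^d(v_m-v_i)$.
\item If $\deg p_i=d$ and $v_i=v_m$, then $a_i=\gamma q^jv_m$, where $\gamma n^j$ is the leading term of $p_m-p_i$.
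\end{itemize}
We say that $f_m$ has \emph{depth $w$} if $f_m=\cS g$, where $g$ is bounded and
\[\cS=\prod_{j=1}^w\ \E_{|t|\leq L_j}T^{tc(z^j)}.\]
Here $L_j\geq(\max\cM)^{k+2}$, and $z^1,\dots,z^w\in\Z^m$ are linearly independent with entries of modulus at most $1/\eta$. Every bounded function has depth $0$. We prove Proposition \ref{inverse} for functions of depth $w$ by downward induction on $w$. Let $U\subseteq\Q^m$ be the span of the $z^j$.

Suppose that $U$ contains a standard basis vector, as it must if $w=m$. By Cramer's rule, $n_0a_i=\sum_jn_jc(z^j)$ for some $i$, with integers $n_0\geq1,n_1,\dots,n_w$ of size $\eta^{-O(1)}$. In view of the three possibilities for $a_i$, the hypothesis of Lemma \ref{move} is satisfied, and we are done. We assume from now on that $U$ contains no standard basis vector.

\subsection{Dual functions}
Write $v=v_m$, and define
\[\Phi_n=e\Bigl(\sum_{i>m}\theta_ip_i(n)\Bigr)f_0\prod_{i=1}^{m-1}T^{\fl{p_i(n)}v_i}f_i,\qquad
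F_M=\sigma_M\mathop{\E}_{\substack{n\in[M]\\ n\equiv r\ (q)}}T^{-\fl{p_m(n)}v}\Phi_n.\]
The unimodular constant $\sigma_M$ is chosen so that
\be\label{dual}
|\Lambda_M|=\int f_mF_M\,d\mu=\int g\cdot\cS F_M\,d\mu.
\ee
The heart of the proof is the following lemma.

\begin{lem}\label{key}
Let $\cN=\sum_u\nu(u)T^u$ be a finite sum with $\sum_u|\nu(u)|=1$. For $\cM'\subseteq\cM$ put $G_{\cM'}=\E_{M\in\cM'}\cN\cS F_M$. If $\|G_\cM\|_2\geq\eta/4$, then there are a large set $\cM'$, an admissible $q'$ and an integer $L\geq(\max\cM')^{k+3}$ such that
\[\bn{G_{\cM'}}_{q'v[L]}\gtrsim1.\]
The implied constants do not depend on $\cN$.
\end{lem}

\begin{proof}[Proof that Lemma \ref{key} completes the induction]
First let $\Pi=\cA_{-Qv[H]}$ and $\cN=(I-\Pi)/2$. If $q'$ divides $Q$, then $\cA_{q'v[L]}\cN$ has norm $O(QH/L)$. So the conclusion of Lemma \ref{key} is impossible, and $\|G_\cM\|_2<\eta/4$. By \eqref{dual},
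\[\eta/2\leq\Bigl|\E_{M\in\cM}\int g\cdot\Pi\cS F_M\,d\mu\Bigr|\leq\|\cA_{Qv[H]}f_m\|_2.\]
This is (a) for $i=m$.

Next let $\cN=I$. By \eqref{dual} we have $\|G_\cM\|_2\geq\eta$, so Lemma \ref{key} applies. Put $B=q'v[L]$ and $f_m'=\cS\cA_{B-B}\overline{G_{\cM'}}$. Then
\[\E_{M\in\cM'}\int f_m'F_M\,d\mu=\bn{G_{\cM'}}_B\gtrsim1.\]
The function $f_m'$ satisfies the hypothesis of Lemma \ref{move} for the set $\cM'$, with $b=v$. That lemma gives (b), and (a) for $i<m$.
\end{proof}

\subsection{Proof of Lemma \ref{key}}
A \emph{state} consists of a large set $\cM'$ and progressions $B_i=b_i[L_i']$, for $1\le i\leq s=O(1)$, such that
\[\bn{G_{\cM'}}_{B_1,\dots,B_s}\gtrsim1\qquad\text{and}\qquad L_i'\geq(\max\cM')^{k+3}.\]
We require each $b_i$ to be of one of two kinds. It is \emph{raw} if $b_i=c(z)$ with $z\in\Z^m\setminus U$ of size $\eta^{-O(1)}$. It is \emph{aligned} if $b_i=q'v$ with $q'$ admissible. We must find a state with a single direction, which is aligned.

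\emph{Step 1: a state exists.}
Let $J=|\cM|$ and $G_M=\cN\cS F_M$. Expanding $\|\sum_MG_M\|_2^2$ and discarding the diagonal terms, we find $M\in\cM$ such that
\[\Bigl|\int G_M\sum_{M'<M}\overline{G_{M'}}\,d\mu\Bigr|\geq\eta^2J/64.\]
So $\cM'=\{M'\in\cM:M'<M\}$ is large, and $|\int G_M\overline{G_{\cM'}}\,d\mu|\gtrsim1$. Expanding $\cN\cS$, we see that $|\Lambda_M|\gtrsim1$ when $f_m$ is replaced by some translate of $\overline{G_{\cM'}}$. Lemma \ref{PET}, with length $(\max\cM')^{k+3}$, now gives a state whose directions are all raw.

\emph{Step 2: splitting the scales.}
Given a state, divide $\cM'$ into $\eta^{-O(1)}$ blocks of consecutive elements, of nearly equal size. This writes $G_{\cM'}$ as a convex combination to which Lemma \ref{two} applies. We obtain large sets $\cM^-,\cM^+\subseteq\cM'$, with $\max\cM^-<\min\cM^+$, such that $G^\pm=G_{\cM^\pm}$ satisfy
\be\label{mixed}
\Bigl|\mathop{\E}_{\substack{h_i\in B_i-B_i\\ i<s}}\int\cA_{B_s}\Delta_hG^-\cdot\overline{\cA_{B_s}\Delta_hG^+}\,d\mu\Bigr|\gtrsim1.
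\ee
We put
\[L=(\max\cM')^{k+2}\qquad\text{and}\qquad L^-=(\max\cM^-)^{k+3}.\]
By lacunarity, the inductive hypotheses may be applied on $\cM^+$ with $L^-$ or $(L^-)^2$ in the role of $H$.

\emph{Step 3: a raw direction can be replaced by an aligned one.}
By symmetry we may suppose that $b_s=c(z)$ is raw. Put $u_h=\overline{\cA_{B_s-B_s}\Delta_hG^-}$. Then \eqref{mixed} says that
\[\Bigl|\E_h\int u_h\,\Delta_hG^+\,d\mu\Bigr|\gtrsim1.\]
Write $\Sigma h$ for the sum of the entries of $h$. The function $\Delta_hG^+$ is $T^{\Sigma h}G^+$ times a lower order factor. Expand this one copy of $G^+$ as an average over $M\in\cM^+$, over $n$, and over the shifts in $\cN$ and $\cS$. We include all these variables in $y$ and apply \eqref{CS}.

The function $\Box(T^{\Sigma h}\Phi_n)$ has the same form as $\Phi_n$, with $f_i$ and $\theta_i$ replaced by
\be\label{derived}
\prod_\omega\mathcal C^{|\omega|}T^{\Sigma h^\omega}f_i\qquad\text{and}\qquad\sum_\omega(-1)^{|\omega|}T^{\Sigma h^\omega}\theta_i.
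\ee
Fix a suitable shift $u$ from $\cN$. It follows that $\E_{M\in\cM^+}|\Lambda_M|\gtrsim1$ for a proportion $\gtrsim1$ of the pairs $(h,h')$, where $\Lambda_M$ is formed from the data \eqref{derived} and from the function $\cS T^{-u}\Box u_h$ in position $m$.

Each $u_h$ is an average along $B_s-B_s$, and $L/L_s'$ is negligible. So $\Box u_h$ changes negligibly under $\E_{|t|\leq L}T^{tc(z)}$. Since $z\notin U$, inserting this operator gives a function of depth $w+1$ in position $m$. Note that $q$, and hence the map $c$, is unchanged. The inductive hypothesis and \eqref{mono} give an admissible $q'$ such that, with $B=q'v[L^-]$,
\[\E_{h,h'}\bn{\Box u_h}_B=\E_{t\in B-B}\,\E_{h,h'}\int\Box(\Delta_tu_h)\,d\mu\gtrsim1.\]
For fixed $h'$ the integrand is $\Delta_tu_h$ times a lower order factor in $h$, and
\[\overline{\Delta_tu_h}=\E_{a,a'\in B_s-B_s}T^{a'}\Delta_h\Delta_{t+a-a'}G^-.\]
Thus \eqref{CS2} and \eqref{mono} yield
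\[\bn{G^-}_{B_1,\dots,B_{s-1},B}\geq\bn{G^-}_{B_1,\dots,B_{s-1},B+B_s-B_s}\gtrsim1.\]
This is a state on $\cM^-$ with one raw direction fewer.

\emph{Step 4: if all directions are aligned and $s\geq2$, then $s$ can be lowered.}
By \eqref{shrink} we may replace both $B_{s-1}$ and $B_s$ by $q'v[L]$, for a suitable admissible $q'$. We do this before carrying out Step 2. Now let $h=(h_1,\dots,h_{s-2})$. For given $h$ and $x$ write
\[\gamma^\pm(t)=(T^{tq'v}\Delta_hG^\pm)(x).\]
Then \eqref{mixed} reads
\[\Bigl|\E_h\int\E_{a,a',t,t'\in[L]}\,\gamma^-(a+t)\,\overline{\gamma^-(a+t')}\ \overline{\gamma^+(a'+t)}\,\gamma^+(a'+t')\,d\mu\Bigr|\gtrsim1.\]
So there are fixed $a',t'$ and a set $E$ of pairs $(h,x)$, of probability $\gtrsim1$, on which
\[\bigl|\E_{a,t\in[L]}\,\gamma^-(a+t)\,\overline{\gamma^-(a+t')}\ \overline{\gamma^+(a'+t)}\bigr|\gtrsim1.\]

Let $\Gamma_1,\Gamma_2,\Gamma_3$ be the Fourier transforms on $\Z$ of $\gamma^-1_{[2L]}$, of $\gamma^+(a'+\cdot)1_{[L]}$ and of $\gamma^-(\cdot+t')1_{[L]}$. On $E$ we have $L^{-2}\int_\T|\Gamma_1\Gamma_2\Gamma_3|\gtrsim1$. On the other hand, Plancherel's identity gives
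\[\int_\T|\Gamma_1\Gamma_2\Gamma_3|\leq\sup_\T\min(|\Gamma_1|,|\Gamma_2|)\int_\T(|\Gamma_1|+|\Gamma_2|)|\Gamma_3|\leq3L\sup_\T\min(|\Gamma_1|,|\Gamma_2|).\]
The two groups of scales therefore have a frequency in common. That is, there are measurable $\phi_h:X\to\Q$ such that, on $E$,
\be\label{common}
|\E_{t\in[2L]}\gamma^-(t)e(-t\phi_h)|\gtrsim1\qquad\text{and}\qquad|\E_{t\in[L]}\gamma^+(a'+t)e(-t\phi_h)|\gtrsim1.
\ee

We use the second inequality to find structure in $\phi_h$. Choose functions $\beta_h$ with $|\beta_h(x)|=1_E(h,x)$ such that
\[\E_h\E_{t\in[L]}\int\beta_h\,e(-t\phi_h)\,T^{(a'+t)q'v}\Delta_hG^+\,d\mu\gtrsim1.\]
Put $\partial\phi=\sum_\omega(-1)^{|\omega|}\phi_{h^\omega}$. Apply \eqref{CS} as in Step 3, with $t$ also included in $y$, and then fix the shifts coming from $\cN$ and $\cS$. For some $u\in\Z^D$ we obtain
\[\E_{h,h'}\E_{M\in\cM^+}\Bigl|\E_n\E_{t\in[L]}\int\Box\beta_h\cdot e(-t\,\partial\phi)\cdot T^{u+(tq'-\fl{p_m(n)})v}\,\Box(T^{\Sigma h}\Phi_n)\,d\mu\Bigr|\gtrsim1.\]
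This remains true when $n$ is restricted to a suitable class $r'\in[qq']$ modulo $qq'$. On that class we replace $t$ by $t+(p_m(n)-p_m(r'))/q'$, with negligible error. The translation no longer depends on $n$, and the phase $e(-p_m(n)\,\partial\phi/q')$ appears instead.

For fixed $h,h',t$ we now have an average of the form \eqref{Lambda} with $m-1$ in place of $m$. In it $\theta_m=-\partial\phi/q'$, and the function in position $0$ vanishes unless $(h,x)\in E$. Part (b) of the inductive hypothesis, with $H=(L^-)^2$, gives an admissible modulus $q_1q'$ such that
\be\label{major}
(h,x)\in E\qquad\text{and}\qquad\|q_1\partial\phi(x)\|_\T\leq(L^-)^{-2}
\ee
for a set of triples $(h,h',x)$ of probability $\gtrsim1$.

We return to the first inequality in \eqref{common}. Put $\psi=\phi_h-\partial\phi$. For fixed $h'$ and any integer $j$, the function $e(j\psi)$ is a lower order factor in $h$. Replace $t$ by $t+q_1\tau$ with $\tau\in[L^-]$. Whenever \eqref{major} holds, we get
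\[\E_{t\in[2L]}\bigl|\E_{\tau\in[L^-]}\gamma^-(t+q_1\tau)\,e(-q_1\tau\psi)\bigr|^2\gtrsim1.\]
By positivity the same bound holds on average over all $(h,h',x)$. Expanding the square gives
\[\E_{h',t,\tau,\tau'}\,\E_h\int T^{(t+q_1\tau')q'v}\Delta_h\Delta_{(\tau-\tau')q_1q'v}G^-\cdot e(-q_1(\tau-\tau')\psi)\,d\mu\gtrsim1.\]
By \eqref{CS2},
\[\bn{G^-}_{B_1,\dots,B_{s-2},\,q_1q'v[L^-]}\gtrsim1.\]
This is a state on $\cM^-$ with $s-1$ aligned directions.

Starting from Step 1, we apply Step 3 until all directions are aligned, and then Step 4 until only one is left. This proves Lemma \ref{key}, and with it Proposition \ref{inverse}.
\qed

\section{The proofs of Theorems \ref{finite} and \ref{infinite}}\label{deduce}

Let $\delta$ be the density or measure of $A$. We may assume that $\delta^{\ell+1}\geq\VE$. Both proofs use the following observation. If numbers in $[0,1]$ have mean at least $\delta^{\ell+1}-\VE/2$, then a proportion at least $\VE/2$ of them exceed $\delta^{\ell+1}-\VE$.

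\subsection{Deduction of Theorem \ref{finite} from Theorem \ref{main}}
Regard $A$ as a subset of $X=(\Z/N\Z)^D$, and let $T_i$ be translation by $v_i$. For $n\leq L\leq N^{1/(k+1)}$, the left side of \eqref{popular} is $I_A(n)+O(1/L)$.

Call an integer $L$ in the stated range \emph{bad} if the asserted count fails. Let $M_1$ be the least bad integer, let $M_{j+1}$ be the least bad integer exceeding $M_j^C$, and continue for as long as possible. The intervals $[M_j,M_j^C]$ cover the bad integers. Suppose that there are more than $\VE^{-C}$ of them, with $C$ large. Theorem \ref{main}, applied with $\VE/4$, gives some $M_j$ and a progression of modulus $q\leq\exp(\VE^{-O(1)})$. By the observation, at least $\VE M_j/4q$ integers $n\in[M_j]$ satisfy \eqref{popular}. This contradicts the badness of $M_j$.

For the last assertion, consider the integers $\lceil\exp(2\VE^{-C})\rceil^{(2C)^j}$ for $0\leq j\leq\VE^{-C}$, where we take $C\in\N$. If $N\geq\exp\exp(\VE^{-2C})$, they are all at most $N^{1/(k+1)}$. Each exceptional interval contains at most one of them, so one of them is not bad. Hence at least $\exp(\VE^{-C})$ integers satisfy \eqref{popular}. Only $O(1)$ of these are roots of some $P_i$ or of some $P_i-P_j$ with $i\ne j$.
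\qed

\subsection{Deduction of Theorem \ref{infinite} from Theorem \ref{main}}
We use the convergence theorem of Walsh \cite{Walsh}, in the form for F\o lner sequences given in \cite{ZK}. It states that for any system, any integer polynomials $R_i$ and any $f_i\in L^\infty$, the averages $\E_{n\in I}\prod_iT_i^{R_i(n)}f_i$ over intervals $I$ converge in $L^2$ as $|I|\to\infty$.

There are only finitely many progressions that can arise in Theorem \ref{main} when it is applied with $\VE/4$. Choose $L$ so large that, for each of them, the average of $I_A(n)$ over its intersection with any interval of length at least $L$ is within $\VE/8$ of its limit. We also take $L$ larger than all the moduli. Now apply Theorem \ref{main} with $\min\cM\geq L$. On the progression that it provides, the average of $I_A(n)$ over every interval $I$ with $|I|\geq L$ is at least $\delta^{\ell+1}-\VE/2$. By the observation, $|R(A,\VE)\cap I|\geq\VE|I|/4q$.
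\qed

\section{The exponential density and the exceptional scales are necessary}\label{examples}

The first example uses Gauss sums modulo many primes at once. This obstruction is familiar from the study of the van der Corput property of the squares, which goes back to Ruzsa; see the discussion in \cite{Sli}.

\begin{propn}
Suppose that $P_1(n)=n^2$. There is $c=c(\ell)>0$ such that, for all small $\VE$, some system contains a set $A$ of measure $1/2$ for which $R(A,\VE)$ has upper density at most $\exp(-c/\VE)$.
\end{propn}

\begin{proof}
Define $Y$ by $\VE=2^{-\ell-4}Y^{-1/2}$. There are $K\asymp Y/\log Y$ primes $p\equiv1\pmod4$ in $[Y,2Y]$. A point of $X_1$ consists of a uniformly random such prime $p$, a uniformly random quadratic non-residue $a$ modulo $p$, and independent uniform points $x\in\T$ and $y\in[0,1]^\Z$. Let $T$ add $a/p$ to $x$ and shift $y$, and let $A_1=\{y_0\leq(1+\cos2\pi x)/2\}$. For $n\neq0$,
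\[\mu(A_1\cap T^{-n^2}A_1)=\tfrac14+\tfrac18\,\E_{p,a}\cos(2\pi an^2/p).\]
If $p\nmid n$, the average over $a$ is $-(1+\sqrt p)/(p-1)\leq-(2Y)^{-1/2}$. So the measure is at most $1/4-1/(32\sqrt Y)$ unless $n$ is divisible by at least $w=\lceil K/(4\sqrt Y)\rceil$ of our primes. The density of such $n$ is at most
\[\binom KwY^{-w}\leq1/w!\leq\exp(-c\sqrt Y).\]

Finally, let $X=X_1^{\Z^{\ell-1}}$. Let $T_1$ act by $T$ in every coordinate, let $T_2,\dots,T_\ell$ be the shifts, and let $A$ be the set of points whose coordinate at $0$ lies in $A_1$. Then $I_A(n)=2^{1-\ell}\mu(A_1\cap T^{-n^2}A_1)$ for all large $n$.
\end{proof}

For one polynomial, Lyall and Magyar \cite{LM} find a positive proportion of optimal return times at every scale. The second example shows that this can fail when degrees are repeated, so that one scale does not suffice in Theorem \ref{main}. It adapts the non-ergodic example of \cite{BHK}.

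\begin{propn}
Let $P_1(n)=n^2$ and $P_2(n)=2n^2+n$. There is $\VE>0$ such that, for every large $L$, some system contains a set $A$ with $|R(A,\VE)\cap[L]|\leq L^{4/5}$.
\end{propn}

\begin{proof}
Behrend's construction gives a finite union of intervals $W\subseteq\T$, of measure $\delta>0$, with
\[\iint1_W(x)1_W(x+y)1_W(x+2y)\,dx\,dy\leq\delta^3/4.\]
Let $X=[0,L^{-3/2}]\times\T$ with normalized measure, let $T_1(\alpha,x)=T_2(\alpha,x)=(\alpha,x+\alpha)$, and let $A=\{x\in W\}$. Suppose that $L^{4/5}\leq n\leq L$. Then $\alpha n\leq L^{-1/2}$, while $\alpha n^2$ is uniform on an interval of length at least $L^{1/10}$. Hence $I_A(n)\leq\delta^3/2$ for large $L$, and we may take $\VE=\delta^3/2$.
\end{proof}

\end{document}
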